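# Abundance over abelian varieties in every dimension and every positive characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *pair* $(X,B)$ is a normal variety with an effective $\mathbb Q$-divisor $B$ such that $K_X+B$ is $\mathbb Q$-Cartier. A nef divisor is *abundant* if its Iitaka dimension $\kappa$ equals its numerical dimension $\nu$.

### Known results

Zhang [Zh] proved that $K_X$ is semiample for a $\mathbb Q$-factorial klt minimal threefold with non-trivial Albanese map in characteristic $p>5$. Xu [Xu] extended this to log canonical threefold pairs with $p>3$. The Albanese hypothesis has since been removed. Bernasconi, Witaszek and Xu [BWX] prove threefold abundance for $p>42$, and the preprint [OA] treats the last open case, $\nu=1$, for $p>3$. Du [Du] gives a numerical criterion for $\nu=1$ that also applies in small characteristic.

In arbitrary dimension, the results I know concern Kodaira dimension zero. Hacon, Patakfalvi and Zhang [HPZ] treat smooth varieties of maximal Albanese dimension with $\kappa=0$. Fan and Zhang [FZ], improving on Ejiri [Ej], prove that a numerically trivial $K_X+B$ is torsion for strongly $F$-regular pairs of index prime to $p$.

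### New results

Let $k$ be an $F$-finite field of any characteristic $p>0$. Let $(X,B)$ be a projective pair over $k$ of any dimension, and let $f:X\to A$ be a morphism to an abelian variety. Put $D=K_X+B$, and let $\eta$ be the generic point of $f(X)$.

**Theorem A.** *Suppose that $D$ is nef and that:*

1. *there is a projective birational crepant morphism from a strongly $F$-regular pair to $(X_\eta,B_\eta)$;*
2. *$D|_{X_\eta}$ is abundant.*

*Then $D$ is abundant. Moreover, $f$ maps the geometric generic fibre of the Iitaka fibration of $D$ onto a translate of an abelian subvariety.*

**Theorem B.** *If $(X,B)$ is strongly $F$-regular and $D$ is semiample over $A$, then $D$ is semiample.*

The geometric generic fibre of $f$ may be non-reduced in both theorems. Over an algebraically closed field, Theorem B applied to the Albanese map shows that $D$ is semiample whenever it is numerically equivalent to a semiample divisor. This contains the numerically trivial case quoted above.

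**Corollary C.** *Let $(X,B)$ be a projective klt pair over an algebraically closed field $k$ of any characteristic $p>0$, with $D=K_X+B$ nef. Suppose that the Albanese image has dimension at least $\dim X-2$. Then*
$$\kappa(D)=\nu(D).$$
*Moreover, $D$ is semiample in each of the following cases:*

- *$\nu(D)\le1$;*
- *$k=\overline{\mathbb F}_p$, and either $\nu(D)\le2$ or $\dim X=3$;*
- *$\dim X=3$ and $p>3$.*

For threefolds the hypothesis says that the Albanese map is non-trivial, so the corollary contains Zhang's theorem. To my knowledge it is new for threefolds with $p=2,3$, and in every dimension at least four for every $p$. I do not prove semiampleness in Corollary C outside the listed cases.

For characteristic zero analogues, see [Fu], [BC] and [Hu].

### Method

Write $D$ as a multiple of the pullback of a divisor $L$ from the base $Z$ of the relative Iitaka fibration. If $L$ is not big, it has degree zero on a natural curve class $\alpha$. Section 3 proves $K_Z\cdot\alpha\le0$, which replaces the canonical bundle formula. Sections 4 and 5 use jets to deduce that certain direct images are numerically flat. Section 6 uses Néron–Tate heights to trivialise them by an isogeny.

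The threshold arguments follow the pattern of Popa and Schnell [PS], brought to characteristic $p$ by Ejiri (see also [EP]). The use of Frobenius with Castelnuovo–Mumford regularity is due to Keeler [Ke2]. Lemma 2.5 adapts [HPZ], and Proposition 5.1(1) is related to the higher Gauss maps of [Ab]. Numerically flat direct images are also central in [FZ].

## 2. Preliminaries

After adjoining a variable to $k$, the data of Theorems A and B are defined over an infinite finitely generated subfield. The hypotheses descend by faithful flatness, and the conclusions are insensitive to field extension. **We therefore assume that $k$ is infinite and finitely generated over $\mathbb F_p$.** We may replace $k$ by $H^0(X,\mathcal O_X)$ or by a finite separable extension.

Varieties are integral but need not be geometrically reduced. We write $\Omega$ for differentials over $\mathbb F_p$ and take $\omega=\det\Omega$ on the regular locus. This is isomorphic to the usual canonical sheaf, and its Frobenius trace is compatible with passage to generic fibres. We write $q=p^e$ and often omit pullback symbols.

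The *generic member* of a base point free system is the member over the function field of the parameter space. It is a localisation of a projective bundle over the variety. Hence it inherits integrality and normality, and adjunction holds.

### Nef divisors

**Lemma 2.1.** *On a projective variety of dimension $n$, let $L,N$ be nef and let $P$ be nef and big. Suppose $\nu=\nu(L)<n$ and $L^\nu NP^{n-\nu-1}=0$. Then $\nu(L+N)=\nu$.*

*Proof.* Since $P$ is ample plus effective, the hypothesis also holds with $P$ very ample. Cutting by generic members, we may assume $n=\nu+1$. If $L+N$ were big, we would have $L^\nu(L+N)>0$, contrary to the hypothesis. ∎

**Lemma 2.2.** *Let $X\to Y$ be a morphism of projective varieties, with $X$ normal. Let $D$ be a nef $\mathbb Q$-Cartier divisor that is abundant on the generic fibre over the image. Then there are a birational morphism $\tilde X\to X$, a fibration $h:\tilde X\to Z$ of normal projective varieties over $Y$, and a nef $\mathbb Q$-Cartier divisor $L$ on $Z$, big over $Y$, with $D\sim_{\mathbb Q}h^*L$. We can arrange that $\tilde X\to X$ is an open immersion over a dense open subset of $Z$.*

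*Proof.* Take the relative Iitaka fibration. On its generic fibre $D$ is $\mathbb Q$-effective, and it is numerically trivial there by abundance. So $D$ is $\mathbb Q$-linearly equivalent to a vertical divisor.

After flattening and normalising, $h$ is equidimensional. By Zariski's lemma, a nef vertical divisor is a multiple of the fibre over each codimension one point. Hence $D\sim_{\mathbb Q}h^*L$ for a Weil $\mathbb Q$-divisor $L$. Locally on $Z$ there is a finite multisection, and taking norms from it shows that $L$ is $\mathbb Q$-Cartier.

Now replace $\tilde X$ by the normalised graph of $X\dashrightarrow Z$. For $H$ ample on $Y$, write $L+H\sim_{\mathbb Q}\text{ample}+E$ with $E\ge0$. A curve contracted by $\tilde X\to X$ maps to an $(L+H)$-trivial curve in $Z$, which lies in $E$. The last assertion follows from Zariski's main theorem. ∎

### Frobenius

Let $Y$ be a normal projective variety over an $F$-finite field. Let $N$ be a Weil divisor, let $\Delta\ge0$, and put $M=N-K_Y-\Delta$. The images of the trace maps
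$$H^0(Y,K_Y+\lceil qM\rceil)\to H^0(Y,N)$$
decrease with $e$. Call the stable image $S^0(Y,\Delta;N)$. It grows when $\Delta$ decreases, and it commutes with finite separable field extensions.

Suppose that $\Lambda$ is very ample and $M-(\dim Y)\Lambda$ is ample. By Serre vanishing, $F^e_*\mathcal O(K_Y+\lceil qM\rceil)$ is $0$-regular, hence globally generated, for $e\gg0$. Under this assumption:

**(2.1)** If $N$ is Cartier and $(Y,\Delta)$ is strongly $F$-regular, then $S^0(Y,\Delta;N)$ is base point free.

Indeed, the trace is then a surjection of sheaves onto $\mathcal O(N)$.

Next let $\pi:U\to T$ be a dominant morphism of varieties over an $F$-finite field. Assume that $U$ is normal and that $T$ and the generic fibre $U_\zeta$ are projective. We do not require $U$ to be proper.

Call a $\mathbb Q$-divisor $M$ on $U$ **$\pi$-free** if some multiple $mM$ is Cartier on $U_\zeta$ and $H^0(U,mM)$ has no base point on $U_\zeta$. Sums of $\pi$-free divisors are $\pi$-free, as are pullbacks of big or semiample divisors on $T$. If $M|_{U_\zeta}$ is semiample and $P$ is big on $T$, then $\epsilon M+P$ is $\pi$-free for small rational $\epsilon>0$.

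**Lemma 2.3.** *Let $N=K_U+\Delta+M$ be a Weil divisor, with $\Delta\ge0$ and with $M$ $\pi$-free and ample on $U_\zeta$. Let $P$ be a big Cartier divisor and $\mathcal H$ a line bundle on $T$. For $e\gg0$ there is a map*
$$(F^e_*\mathcal H)^{\oplus}\to\pi_*\mathcal O(N+P)$$
*from a finite direct sum, whose image has generic stalk $S^0(U_\zeta,\Delta;N)$. In particular, if $\Lambda$ is very ample on $T$, this space is spanned by elements of $H^0(U,N+(\dim T+1)\Lambda)$.*

*Proof.* Choose $m$ as in the definition of $\pi$-free. The module
$$\bigoplus_{0\le i<m,\ j\ge0}H^0(U_\zeta,K_U+\lceil iM\rceil+jmM)$$
is finite over the $k(T)$-algebra generated by $H^0(U,mM)$. The poles of its generators are bounded by a Cartier divisor $Q$ from $T$. So for every $e$, the space $H^0(U_\zeta,K_U+\lceil qM\rceil)$ is spanned by $H^0(U,K_U+\lceil qM\rceil+Q)$.

For $e\gg0$ the sheaf $\mathcal H$ embeds in $\mathcal O(qP-Q)$. We get a generically surjective map $\mathcal H^\oplus\to\pi_*\mathcal O(K_U+\lceil qM\rceil+qP)$. Apply $F^e_*$ and compose with the trace.

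For the last assertion take $P=\Lambda$ and $\mathcal H$ sufficiently ample. Then $(F^e_*\mathcal H)((\dim T)\Lambda)$ is $0$-regular. ∎

**Lemma 2.4.** *Let $(Y,B)$ be a projective strongly $F$-regular pair over an $F$-finite field $K=H^0(Y,\mathcal O_Y)$, and let $H$ be Cartier. There is $\delta>0$ such that $(Y_{K'},B+\delta\Gamma)$ is strongly $F$-regular for every finite separable $K'/K$ and every $\Gamma\in|H_{K'}|$.*

*Proof.* The multiplicities of $\Gamma$ are bounded by its degree $d$ in a fixed projective embedding. Fix $q_0=p^{e_0}>d$. Work on one of finitely many affine charts $\operatorname{Spec}R$ trivialising $H$, and write $\Gamma=\operatorname{div}\gamma$. Put
$$C_e=\operatorname{Hom}_R\big(F^e_*R(\lceil(q-1)B\rceil),R\big).$$
This module commutes with extension to $K'$. Let $\phi_i$ generate $C_{e_0}$, and let $J\subset R_{K'}$ be the ideal generated by the $\phi_i(\gamma)$.

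Since $K'=K\cdot K'^{q_0}$, the element $\gamma$ is a $K'^{q_0}$-linear combination of a fixed finite subset of $R$. Hence $J$ is generated by polynomials of bounded degree. It is the unit ideal at regular points outside $\operatorname{Supp}B$, because $\gamma\notin\mathfrak m^{[q_0]}$ there. By the effective Nullstellensatz, $J$ contains a nonzero $c\in R$ independent of $K'$ and $\gamma$.

Strong $F$-regularity gives $\psi\in C_{e_1}$ with $\psi(c)=1$. Composing, we find an element of $C_{e_0+e_1}\otimes K'$ sending $\gamma$ to $1$. Thus $(Y_{K'},B+t\Gamma)$ is sharply $F$-pure for $t=1/(p^{e_0+e_1}-1)$. Since $(Y_{K'},B)$ is strongly $F$-regular, any $\delta<t$ works. ∎

### Finite covers of abelian varieties

Here the ground field is algebraically closed. A *unipotent* bundle on $A$ is an iterated extension of $\mathcal O_A$. It is trivialised by a power of $[p]$, since $[p]^*$ kills $H^1(A,\mathcal O_A)$.

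For a coherent sheaf $\mathcal G$, put $V^0(\mathcal G)=\{P\in\operatorname{Pic}^0A: H^0(\mathcal G\otimes P)\ne0\}$. We use two facts from [Zh, §3].

- There is a contravariant functor $\mathcal U$ with a natural map $\mathcal G^\vee\to\mathcal U(\mathcal G)$. If $V^0(\mathcal G)$ is finite, then $\mathcal U(\mathcal G)$ is functorially a direct sum, over $P\in V^0(\mathcal G)$, of unipotent bundles twisted by $P^{\pm1}$ [Zh, 3.4–3.6].
- This map is injective if $\mathcal G$ is torsion-free and admits a generically surjective map $F_*\mathcal G\to\mathcal G$. This is [Zh, Theorem 3.7(i)] applied to the sheaves $F^{e_i}_*\mathcal G$ with rapidly increasing $e_i$. The vanishing hypothesis of that theorem is checked in [HP, §3.1].

**Lemma 2.5.** *Let $\pi:Y\to A$ be finite, surjective and separable, with $Y$ normal. Suppose that $h^0(mK_Y+P)\le1$ for all $m\ge1$ and $P\in\operatorname{Pic}^0A$. Then $\pi$ is étale.*

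*Proof.* Put $\mathcal G=\pi_*\omega_Y$. For $P\in V^0(\mathcal G)$ let $\Gamma_P$ be the member of $|K_Y+P|$. It determines $P$ up to finitely many choices.

Suppose that $V^0(\mathcal G)$ contains a curve $C$. For $m>\dim A$, the sum map $C^m\to\operatorname{Pic}^0A$ has an infinite fibre. On this fibre $\sum\Gamma_{P_i}$ is constant by hypothesis, which leaves only finitely many choices for the $P_i$. This contradiction shows that $V^0(\mathcal G)$ is finite.

We have $V^0(F^e_*\mathcal G)=\{P:P^q\in V^0(\mathcal G)\}$. For $e\gg0$ this set meets $V^0(\mathcal G)$ only in torsion points. The composite
$$\mathcal G^\vee\to(F^e_*\mathcal G)^\vee\to\mathcal U(F^e_*\mathcal G)$$
is injective. By naturality it factors through the summands of $\mathcal U(\mathcal G)$ indexed by torsion points. As $\mathcal G$ is reflexive, $[n_0]^*\mathcal G$ is generically globally generated for some $n_0$.

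Let $Y'$ be the normalisation of a component of $Y\times_{A,[n_0]}A$. The pullback of $K_Y$ to $Y'$ has Iitaka dimension zero. Its sections span a $k(A)$-space of dimension $\deg(Y'/A)$, so this degree is one. Hence $[n_0]$ factors through $Y$. Since $\pi$ is separable, $Y$ is an intermediate cover of the étale part of $[n_0]$. ∎

## 3. A substitute for the canonical bundle formula

Until the end of Section 6, assume the hypotheses of Theorem A, with $k=H^0(X,\mathcal O_X)$.

Extend the crepant model of $X_\eta$ to a projective birational morphism $X_1\to X$. Lemma 2.2 gives $X_2\to X_1$ and $h:X_2\to Z$ over $A$, with
$$D\sim_{\mathbb Q}\lambda L,\qquad \lambda\in\mathbb Q_{>0},$$
where $L$ is a nef Cartier divisor, big over $A$. We also write $f$ for $Z\to A$.

Define $B_i$ by $K_{X_i}+B_i=D$. Its negative components are exceptional over $X$. Let $\xi$ be the generic point of $Z$. The pair $(X_{2,\xi},B_2)$ is a localisation of $(X_{1,\eta},B_1)$, so it is strongly $F$-regular.

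Let $\Theta$ be very ample on $A$. Then $L+\Theta$ is nef and big. Put
$$g=\dim A,\quad n=\dim Z,\quad \rho=\dim Z_\eta,\quad r=\dim X_{2,\xi},\quad \nu=\nu(L).$$
If $\nu=n$, Theorem A is clear. **Assume $\nu<n$**, and set
$$c=n-\nu-1,\qquad \alpha=L^\nu\Theta^c.$$
Then $L\cdot\alpha=0$ and $\Theta\cdot\alpha>0$.

The letter $l$ denotes a power of a fixed prime different from $p$. Let $Z_l$ be a connected component of $Z\times_{A,[l]}A$. Let $\Theta_l$ be the pullback of $\Theta$ by the second projection, so that $\Theta_l\equiv\Theta/l^2$ on $Z_l$.

**Proposition 3.1.** $K_Z\cdot\alpha\le0$.

*Proof.* **Step 1: cutting down.** Let $Z'\subset Z_l$ be the intersection of $c$ generic members of the pullback of $|\Theta|$ by the second projection. It is normal of dimension $\nu+1$, and $K_{Z'}=K_Z+c\Theta_l$. On $Z'$ we have $L^{\nu+1}=0$ and $\theta:=L^\nu\Theta_l>0$. We will prove
$$K_{Z'}\cdot L^\nu\le C\theta\tag{3.1}$$
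with $C$ independent of $l$. This gives $K_Z\cdot\alpha\le C\,\Theta\cdot\alpha/l^2$, which proves the proposition.

Let $X_2'=X_2\times_ZZ'$, and let $U\subset X_2'$ be the complement of the negative components of $B_2$. On $U$ we have
$$B_2\ge0,\qquad K_U+B_2\sim_{\mathbb Q}\lambda L+c\Theta_l.$$
The generic fibre $U_\zeta$ of $h:U\to Z'$ is a base change of $X_{2,\xi}$. The field extension is a fixed purely transcendental one followed by a finite separable one.

Fix a Cartier divisor $H$ on $X_2$ that is $2r+2$ times a very ample divisor. By Lemma 2.4 there is a rational $\delta\in(0,1/4]$, independent of $l$, such that $(U_\zeta,B_2+\delta\Gamma)$ is strongly $F$-regular for all $\Gamma\in|2H|_{U_\zeta}|$. The number $R=h^0(U_\zeta,2H)$ is also independent of $l$.

**Step 2: Riemann–Roch.** For a coherent sheaf $\mathcal G$ on $Z'$ put
$$\chi'(\mathcal G)=\big(c_1(\mathcal G)-\tfrac12\operatorname{rk}(\mathcal G)K_{Z'}\big)\cdot L^\nu.$$
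Then $\chi(\mathcal G(sL))=\chi'(\mathcal G)s^\nu/\nu!+o(s^\nu)$. Since $L$ is nef, $h^i(\mathcal G(sL))=O(s^{\nu+1-i})$. This is [Laz, 1.4.40], a consequence of Fujita vanishing, which holds over any field [Ke1]. For $i\ge2$ these terms are $o(s^\nu)$. Hence:

- **(a)** If $H^0(\mathcal G(sL))=0$ for all $s\gg0$, then $\chi'(\mathcal G)\le0$.
- **(b)** If $\mathcal G$ is a quotient of a sheaf $\mathcal G'$ with $H^1(\mathcal G'(sL))=0$ for all $s\gg0$, then $\chi'(\mathcal G)\ge0$.

**Step 3: normalising $H$.** Let $H_X$ be ample on $X$, and put $\beta=H_X^rD^\nu$ on $X_2'$. This class is nonnegative on effective divisors. It vanishes on $L$ and on the components of $X_2'\setminus U$, and it is positive on $\Theta_l$.

Consequently, the numbers $t$ for which some $H+t\Theta_l+sL$ is $\mathbb Q$-effective on $U$ are bounded below. Such $t$ exist, because $L+\Theta_l$ is big on $Z'$. After adding an integer multiple of $\Theta_l$ to $H$, we may therefore assume:

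- there is an effective $\Gamma\sim2H+s_0L$ on $U$, for some $s_0\in\mathbb Z$;
- $H^0(U,2H-2\Theta_l+sL)=0$ for every $s\in\mathbb Z$.

Define the real number
$$\tau=\inf\{t\in\mathbb Q: H+t\Theta_l+sL\text{ is $h$-free for some }s\in\mathbb Q\}.$$

**Step 4: bounding $\tau$.** Let $a>c+(1-2\delta)\tau$ be an integer, and put $N=H+a\Theta_l+sL$ with $s\gg0$. Then
$$N-K_U-B_2-\delta\Gamma\sim_{\mathbb Q}(1-2\delta)(H+t\Theta_l+s_1L)+\epsilon\Theta_l+s_2L,$$
where $H+t\Theta_l+s_1L$ is $h$-free and $\epsilon,s_2>0$. So this divisor is $h$-free. By (2.1), $S^0(U_\zeta,B_2+\delta\Gamma;N)$ is base point free.

By Fujita vanishing, choose a line bundle $\mathcal H$ on $Z'$ whose nef twists have no higher cohomology. Apply Lemma 2.3 with $P=L+\Theta_l$, and put $\mathcal G=F^e_*\mathcal H$. All nef twists of $\mathcal G$ have vanishing $H^1$.

Let $\Sigma\subset Z'$ be a generic member of $|\Theta_l|$. For $s'\ge0$, sections of $\mathcal G(\Theta_l+s'L)|_\Sigma$ lift to $Z'$. Since $L|_\Sigma$ is big, these sections generate at the generic point of $\Sigma$ when $s'\gg0$. So $\mathcal G(\Theta_l+s'L)$ is generically globally generated.

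Twist the map of Lemma 2.3 by $\Theta_l+s'L$ and take its image. We obtain a coherent subsheaf
$$\mathcal E\subset h_*\mathcal O_U(H_1),\qquad H_1=H+(a+2)\Theta_l+s''L.$$
It is generically globally generated, its generic stalk is base point free on $U_\zeta$, and $\chi'(\mathcal E)\ge0$ by (b).

In particular $\tau\le a+2$. Taking the least admissible $a$ gives $\tau\le c+(1-2\delta)\tau+3$, that is,
$$\tau\le(c+3)/(2\delta).$$
We can therefore fix an admissible $a>0$ independent of $l$, and construct $\mathcal E$ for this $a$.

**Step 5: conclusion.** Put $C_0=R(2a+6)$. By the normalisation of $H$ and (a), every coherent $\mathcal F\subset h_*\mathcal O_U(2H_1)$ satisfies $\chi'(\mathcal F(-(2a+6)\Theta_l))\le0$. Thus
$$\chi'(\mathcal F)\le C_0\theta.\tag{3.2}$$

Choose nonzero $\sigma_1,\sigma_2\in H^0(\mathcal E)$ whose divisors on $U_\zeta$ have no common component. Let $\mathcal N$ be the kernel of
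$$\mathcal E^{\oplus2}\to h_*\mathcal O_U(2H_1),\qquad (x,y)\mapsto x\sigma_2-y\sigma_1.$$
Since $U_\zeta$ is normal and has only constant global functions, $\mathcal N$ has rank one. Applying (3.2) to the image gives $\chi'(\mathcal N)\ge-C_0\theta$.

The first projection embeds $\mathcal N$ in $\mathcal E$. Multiplication then gives a rank one subsheaf $\mathcal N_2\subset h_*\mathcal O_U(2H_1)$ with $c_1(\mathcal N_2)=2c_1(\mathcal N)$. Therefore
$$\tfrac12K_{Z'}\cdot L^\nu=\chi'(\mathcal N_2)-2\chi'(\mathcal N)\le3C_0\theta.$$
This proves (3.1). ∎

## 4. Adjoint sections and jets

Let $W$ be the normalisation of a subvariety of $X_2$ that is generically finite and surjective over $Z$. Write $w:W\to Z$ for the induced map. On $W$ write
$$L+\Theta\sim_{\mathbb Q}H_W+E,\qquad H_W\text{ ample},\quad E\ge0.$$
Fix an integer $m\gg0$. The space $S^0(W_\eta,\epsilon E;K_W+mL)$ is independent of $\epsilon$ for small $\epsilon>0$. Let
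$$V_\eta\subset H^0(Z_\eta,K_Z+mL)$$
be its image under the trace $w_*\omega_W\to\omega_Z$.

**Lemma 4.1.**

1. *$V_\eta$ is nonzero and defines a birational map on $Z_\eta$.*
2. *For every $l$, the pullback of $V_\eta$ to $Z_l$ is spanned by elements of $H^0(Z_l,K_Z+mL+(g+2)\Theta_l)$.*

*Proof.* (1) The space $V_\eta$ contains the trace of $S^0(W_\eta,mE;K_W+mL)$. Let $\Lambda$ be very ample on $Z_\eta$, and take $m$ so large that $mH_W-(\rho+1)\Lambda$ is ample on $W_\eta$. For $e\gg0$ the sheaf
$$w_*F^e_*\mathcal O(K_W+\lceil qm(L-E)\rceil)\otimes\mathcal O(-\Lambda)$$
is $0$-regular on $Z_\eta$. It maps nontrivially to $\mathcal O(K_Z+mL-\Lambda)$. Hence $V_\eta\supset\sigma\cdot H^0(Z_\eta,\Lambda)$ for some $\sigma\ne0$.

(2) On each component of $W\times_ZZ_l$, the divisor
$$mL+\Theta_l-\epsilon E\sim_{\mathbb Q}(m-\epsilon)L+\epsilon H_W+(\Theta_l-\epsilon\Theta)$$
is ample for small $\epsilon>0$. Apply Lemma 2.3 with $N=K_W+mL+\Theta_l$ and $\Delta=\epsilon E$, and take traces. ∎

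Every prime divisor on $Z$ has nonnegative degree on $\alpha$. Call it **null** if the degree is zero. Call a rational function **null** if all its poles are null.

For a coherent sheaf $\mathcal G$ on the regular locus $Z^\circ$, put $\deg\mathcal G=c_1(\mathcal G)\cdot\alpha$. Deleting null divisors does not affect degrees.

Call $\mathcal G$ **balanced** if $\deg\mathcal G=0$ and all its subsheaves have degree at most zero. By additivity of degree, balanced sheaves are closed under kernels, cokernels and extensions. A balanced sheaf is free at the generic point of each non-null divisor, since torsion there would have positive degree.

For $T\in\{\mathbb F_p,k,A\}$, let $\mathcal P^j_T=\mathcal O_{Z^\circ\times_TZ^\circ}/I^{j+1}$, where $I$ is the ideal of the diagonal. View it as a sheaf on $Z^\circ$ through the first projection.

**Lemma 4.2.** *We have $K_Z\cdot\alpha=0$, and all the sheaves $\mathcal P^j_T$ are balanced.*

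*Proof.* Put $N_l=K_Z+mL+(g+3)\Theta_l$. By Lemma 4.1, ratios of sections of $N_l$ generate $k(Z_l)$ over $k$. So $\Omega(2N_l)$ is generically generated by its sections $\sigma\,d\sigma'-\sigma'\,d\sigma$ and $\sigma^2dx$ with $x\in k$.

Every quotient $\mathcal Q$ of $\operatorname{Sym}^i\Omega$ therefore satisfies
$$\deg\mathcal Q\ge-2i\operatorname{rk}(\mathcal Q)\big(K_Z\cdot\alpha+(g+3)\Theta\cdot\alpha/l^2\big).$$
Letting $l\to\infty$ and using Proposition 3.1 gives $\deg\mathcal Q\ge0$. Taking $\mathcal Q=\Omega$ gives $K_Z\cdot\alpha=0$. So each $\operatorname{Sym}^i\Omega$ is balanced, and so is their iterated extension $\mathcal P^j_{\mathbb F_p}$.

The sheaf $\mathcal P^j_k$ is the quotient of $\mathcal P^j_{\mathbb F_p}$ by the ideal generated by the global sections $1\otimes x-x\otimes1$, where $x$ runs over generators of $k$. It is thus the cokernel of a map between balanced sheaves.

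Similarly, $\mathcal P^j_A$ is the quotient of $\mathcal P^j_k$ by an ideal with finitely many global generators. These are the pullbacks of generators of $\mathfrak m_{A,0}$ under $(z,z')\mapsto f(z')-f(z)$. ∎

The graded pieces $I^i/I^{i+1}$ are balanced as well. Let $\mathcal N$ be a line bundle near the diagonal, and let $\mathcal G$ be a vector bundle with a generically injective map to $\mathcal P^j_T\otimes\mathcal N$. These data need only be defined outside null divisors and a set of codimension two. Filtering by powers of $I$ gives
$$\deg\mathcal G\le\operatorname{rk}(\mathcal G)\deg(\mathcal N|_{\rm diagonal}).\tag{4.1}$$

We will verify injectivity as follows. A field extension of a geometrically irreducible variety is irreducible and has no embedded points. By Krull's intersection theorem, a finite-dimensional space of sections of a line bundle on it injects into the $j$-jets at any given point for $j\gg0$.

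## 5. The nondegenerate case

Call $\alpha$ **nondegenerate** if $N\cdot\alpha>0$ for every nef divisor $N\not\equiv0$ on $A$, over every finite separable extension of $k$. We assume this in Sections 5 and 6.

**Proposition 5.1.**

1. *$f:Z\to A$ is surjective, and every null function algebraic over $k(A)$ is constant.*
2. *Every prime divisor whose image in $A$ has codimension at least two is null.*
3. *After a finite separable extension of $k$, and after replacing $A$ by an étale cover through which $f$ factors, $Z_\eta$ is geometrically irreducible.*

*Proof.* (1) Let $u$ be a null function, possibly constant. Let $Y\subset A\times\mathbb P^1$ be the closure of the image of $(f,u)$. For a sufficiently ample line bundle $\mathcal O(1)$ on $A\times\mathbb P^1$, the spaces $H^0(Y-a,\mathcal O(1))$, $a\in A$, form a globally generated vector bundle $\mathcal Q$ on $A$. Its classifying map sends $a$ to the Hilbert point of the translate $Y-a$.

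Let $\mathcal N$ be the pullback of $\mathcal O(1)$ under
$$(z,z')\mapsto(f(z')-f(z),u(z')).$$
Pulling back sections gives $f^*\mathcal Q\to\mathcal P^j_k\otimes\mathcal N$. This map is generically injective for $j\gg0$, because $Z$ is geometrically irreducible.

On the diagonal, $\mathcal N$ is a multiple of the polar divisor of $u$, so it has degree zero. By (4.1) and nondegeneracy, $\det\mathcal Q\equiv0$. The classifying map is therefore constant, so $Y$ is invariant under all translations. Both assertions follow.

(2) Let $z$ be the generic point of a non-null divisor. The function $j\mapsto\dim_{k(z)}(\mathcal P^j_A\otimes k(z))$ is the Hilbert–Samuel function of $Z\times_A\operatorname{Spec}k(z)$ at the rational point $z$. As $\mathcal P^j_A$ is free at $z$, it agrees with the corresponding function at the generic point of $Z$. So the fibre of $f$ has dimension $\rho$ at $z$. Hence $f(z)$ has codimension at most one.

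(3) Let $Y$ now be the normalisation of $A$ in the separable algebraic closure of $k(A)$ in $k(Z)$. It suffices to show that $Y\to A$ is étale.

Let $z$ be the generic point of a non-null divisor, with image $y\in Y$. By (2), $Z\to Y$ is flat at $z$. For $u\in\mathcal O_{Y,y}$, the element $1\otimes u-u\otimes1$ vanishes generically in $\mathcal P^j_A$ by separability. It therefore vanishes in the free module $(\mathcal P^j_A)_z$ for every $j$. By Krull's theorem and faithful flatness, it vanishes in the local ring of $Y\times_AY$ at the diagonal point $y$. So $Y\to A$ is unramified at $y$. Thus every divisor of $Z$ lying over the ramification locus is null.

Define the degree of a Weil divisor on $Y$ by pulling it back to $Z$ over the regular locus of $Y$. By (2), this respects linear equivalence.

Let $\bar Y$ be the normalisation of $Y_{\bar k}$. Its canonical divisor is supported over the ramification locus. Let $u$ be a ratio of two sections of $iK_{\bar Y}+P$, with $i\ge1$ and $P\in\operatorname{Pic}^0(A_{\bar k})$. Work over a finite extension of $k$ where all these are defined.

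The divisors of the two sections push forward to effective divisors of degree zero on $Y$. So the coefficients of the characteristic polynomial of $u$ over $k(Y)$ are null functions. They are constant by (1), so $u$ is constant.

By Lemma 2.5, $\bar Y\to A_{\bar k}$ is étale. Étale covers are unaffected by purely inseparable base change, so $Y\to A$ is étale. ∎

Replace $A$ by this cover, and $\Theta$ by a very ample multiple of its pullback. This only rescales $\alpha$, and it preserves nondegeneracy.

Let $N$ be a Weil divisor on $Z$ and let $\mathcal G\subset f_*\mathcal O(N)$ be coherent. By (3), the map $f^*\mathcal G\to\mathcal P^j_A\otimes\mathrm{pr}_2^*\mathcal O(N)$ is generically injective for $j\gg0$. By (2) we may discard the locus where $\mathcal G$ is not locally free. So (4.1) gives
$$f^*c_1(\mathcal G)\cdot\alpha\le\operatorname{rk}(\mathcal G)\,N\cdot\alpha.\tag{5.1}$$

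**Lemma 5.2.** $\nu=\rho$.

*Proof.* Choose an ample $H$ on $Z$ with $R^if_*\mathcal O(H+jL)=0$ for all $i>0$ and $j\ge0$ [Ke1]. Riemann–Roch for singular varieties gives
$$c_1(f_*\mathcal O(H+jL))=\frac{j^{\rho+1}}{(\rho+1)!}f_*(L^{\rho+1})+O(j^\rho).$$
The rank is $O(j^\rho)$ and $L\cdot\alpha=0$. Hence (5.1) shows that $f_*(L^{\rho+1})$ has degree at most zero on $\alpha$.

This divisor class on $A$ is pseudo-effective, hence nef, hence numerically trivial by nondegeneracy. So $L^{\rho+1}\Theta^{g-1}=0$. On the other hand, $L^\rho\Theta^g>0$ and $L^\nu\Theta^{n-\nu}>0$. The Khovanskii–Teissier inequalities force $\nu=\rho$. ∎

Let $V\subset f_*\mathcal O(K_Z+mL)$ be the subsheaf of sections lying generically in $V_\eta$. Put $\mathcal V=V^{\vee\vee}$.

**Lemma 5.3.** *$\mathcal V$ is a numerically flat vector bundle.*

*Proof.* By Lemma 4.1(2), $[l]^*\mathcal V\otimes\mathcal O((g+2)\Theta)$ is generically globally generated for every $l$. Hence $c_1(\mathcal V)$ is nef. By (5.1), Lemma 4.2 and nondegeneracy, $c_1(\mathcal V)\equiv0$.

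Work over $\bar k$. Choose global sections forming a generic basis of $[l]^*\mathcal V\otimes\mathcal O((g+2)\Theta)$. By reflexivity, they trivialise it outside a divisor
$$\Sigma_l\equiv\operatorname{rk}(\mathcal V)(g+2)\Theta.$$

Effective divisors in this numerical class form a bounded, translation-invariant family. Those containing $A[l]$ form closed subsets that decrease with $l$. Their intersection is empty, because $\bigcup_lA[l]$ is dense. So for $l\gg0$, the divisor $\Sigma_l$ contains no coset of $A[l]$.

It follows that $\mathcal V$ is locally free. Also, every curve in $A$ has a preimage component not contained in $\Sigma_l$. So the $\mathbb Q$-twist $\mathcal V\langle(g+2)\Theta/l^2\rangle$ is nef. Letting $l\to\infty$ shows that $\mathcal V$ is nef, and it has $c_1\equiv0$. ∎

By [Lan, §6] (see also [FZ, §3.1]), a numerically flat bundle on an abelian variety over $\bar k$ has the form
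$$\mathcal V_{\bar k}=\bigoplus_i\mathcal U_i\otimes P_i,\qquad \mathcal U_i\text{ unipotent},\quad P_i\in\operatorname{Pic}^0(A_{\bar k}).$$

## 6. Torsion

**Proposition 6.1.** *Each $P_i$ is torsion. Consequently $[n_0]^*\mathcal V$ is trivial for some $n_0>0$.*

*Proof.* After a finite separable extension of $k$, a surjection $\mathcal V_{\bar k}\to P_i$ is defined over a purely inseparable extension $k'$ with $k'^q\subset k$. The absolute Frobenius $F^e$ of $A$ factors through $A_{k'}$. We obtain a surjection
$$F^{e*}\mathcal V\to P\tag{6.1}$$
on $A$, where $P_{\bar k}\cong P_i^q$. Fix this $q$. We show that $P$ is torsion.

**Step 1: models.** Let $S$ be a normal projective variety over $\mathbb F_p$ with function field $k$, and fix a polarisation on it. For each prime divisor $v$ of $S$, consider the Néron model of $A$ over $\mathcal O_{S,v}$. Let $\tilde v$ be the valuation of $k(A)$ given by the identity component of its special fibre.

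Choose normal projective models over $S$,
$$\mathscr W\to\mathscr Z\to\mathscr A,\qquad \mathscr W\to\mathscr X\to\mathscr A,$$
of $W\to Z\to A$ and $W\to X_1\to A$. We may assume that every $\tilde v$ is a divisor on $\mathscr A$. We may also assume that $L$ extends to a Cartier divisor $\mathscr L$ on $\mathscr Z$, and $D$ to a $\mathbb Q$-Cartier divisor $\mathscr D$ on $\mathscr X$.

Adding pullbacks of ample divisors on $S$, first to $\mathscr D$ and then to $\mathscr L$, we arrange that:

- $\mathscr D\sim_{\mathbb Q}K_{\mathscr X}+\mathscr B$, where $\mathscr B$ extends $B_1$ and its part vertical over $S$ is effective;
- on $\mathscr W$, the divisor $\lambda\mathscr L-\mathscr D$ is $\mathbb Q$-linearly equivalent to an effective divisor vertical over $S$.

Fix a very ample $\Lambda$ on $\mathscr A$ and an ample $H$ on $\mathscr X$. Put $d=\dim\mathscr A$.

For $a\in A(k)$, let $\mathscr A_a$ be the domain of the rational translation $t_a:\mathscr A\dashrightarrow\mathscr A$. It contains $A$ and all points of codimension one. Put $\Lambda_a=t_a^*\Lambda$. Let $\mathscr X_a,\mathscr Z_a,\mathscr W_a$ be the preimages of $\mathscr A_a$. Below, *free* means $\pi$-free for the map $\pi$ to $\mathscr A$ obtained by composing with $t_a$.

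**Step 2: for every $a$ and all small $\epsilon>0$, the divisor $\mathscr D+\epsilon H+(d+4)\Lambda_a$ is free on $\mathscr X_a$.**

Let $U\subset\mathscr X_a$ be the complement of the negative components of $\mathscr B$. Its generic fibre is $X_{1,\eta}$, on which $M=\mathscr D+\epsilon H$ is ample. Let
$$\tau=\inf\{t\ge0:M+t\Lambda_a\text{ is free on }U\}.$$
Take $j$ large and divisible, and put $b=\lfloor(j-1)\tau\rfloor+1$ and $N=jM+b\Lambda_a$. Then
$$N-K_U-\mathscr B\sim_{\mathbb Q}(j-1)M+b\Lambda_a+\epsilon H$$
is free. By (2.1) and Lemma 2.3, $N+(d+1)\Lambda_a$ is free. Hence $j\tau\le(j-1)\tau+d+2$, so $M+(d+3)\Lambda_a$ is free on $U$.

It remains to bound poles along the deleted divisors, which are exceptional for $\mu:X_1\to X$. Choose a Cartier divisor $H_X\ge\mu_*(H|_{X_1})$. A section of $j(M+(d+3)\Lambda_a)$ on $U$ gives a section of $j(D+\epsilon H_X+(d+3)\Lambda_a)$ on $X$. Pulling this back shows that its poles are bounded by $j\epsilon Q$, for a fixed divisor $Q$ supported on the deleted components.

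So $M+\epsilon Q+(d+3)\Lambda_a$ is free on $\mathscr X_a$. Since $Q$ misses the generic fibre, $\Lambda_a-\epsilon Q$ is free for small $\epsilon$. Adding the two proves the claim.

**Step 3: there is an integer $C$, independent of $a$, such that $V_\eta$ is spanned by elements of $H^0(\mathscr Z_a,K_{\mathscr Z}+m\mathscr L+C\Lambda_a)$.**

Put $C_1=\lceil(d+4)/\lambda\rceil$. By Step 2, $\mathscr L+\epsilon'H+C_1\Lambda_a$ is free on $\mathscr W_a$ for all small $\epsilon'>0$.

Let $\mathscr E$ be the closure of $E$ in $\mathscr W$. Fix a rational $\gamma>0$ such that $\mathscr L-\mathscr E-\gamma H$ is ample on $W_\eta$. We have
$$m\mathscr L-\epsilon\mathscr E=\big((m-\epsilon)\mathscr L+\gamma\epsilon H\big)+\epsilon(\mathscr L-\mathscr E-\gamma H).$$
So for small $\epsilon$, the divisor $m\mathscr L-\epsilon\mathscr E+(mC_1+1)\Lambda_a$ is free, and it is ample on $W_\eta$. Apply Lemma 2.3 with $\Delta=\epsilon\mathscr E$ and take traces. This gives the claim with $C=mC_1+d+2$.

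**Step 4: heights.** Extend $V$ to the subsheaf $\bar V\subset f_*\mathcal O(K_{\mathscr Z}+m\mathscr L)$ of sections lying generically in $V_\eta$. Choose a Weil divisor $\bar P$ on $\mathscr A$ extending $P$, such that (6.1) gives a regular map $F^{e*}\bar V\to\mathcal O(\bar P)$. Step 3 shows that
$$H^0(\mathscr A_a,\bar P+qC\Lambda_a)\ne0\quad\text{for every }a\in A(k).\tag{6.2}$$

Let $A^0(k)$ be the finite-index subgroup of points reducing to the identity component at every $v$. Translations by these points fix each $\tilde v$. From now on, record divisors only along the prime divisors of $A$ and along the $\tilde v$.

Since $P$ is translation invariant on $A$, for $a\in A^0(k)$ we have
$$t_{-a}^*\bar P\sim\bar P-\sum_vd_v(a)\,\tilde v.$$
The class $d(a)=\sum_vd_v(a)\,v$ defines a homomorphism $A^0(k)\to\operatorname{Cl}(S)$. By Néron's description of canonical heights [Lang, Ch. 11, §5], its degree is the canonical height $\hat h_P(a)$.

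Let $\mathcal F$ be the sheaf on $S$ with generic stalk $H^0(A,P+qC\Lambda)$, defined at $v$ by regularity along $\tilde v$ as a section of $\bar P+qC\Lambda$. This sheaf is coherent. Over a dense open set it is the direct image from an abelian scheme. At each remaining $v$, the valuation $\tilde v$ still defines a norm after extending scalars to the completion $k_v$, so its unit ball is a finitely generated lattice.

Translating (6.2) by $-a$ gives a nonzero map $\mathcal O_S(d(a))\to\mathcal F$. Degrees of rank one subsheaves of $\mathcal F$ are bounded above. So the homomorphism $\hat h_P$ is bounded above on $A^0(k)$, and is therefore zero.

Take a symmetric ample $\Theta_0$, and choose $a\in A^0(k)$ such that $t_a^*\Theta_0-\Theta_0$ is a positive multiple of $P$. Then $\hat h_P(a)=0$ gives $\hat h_{\Theta_0}(a)=0$. The constant field of $k$ is finite, so the Northcott property shows that $a$ is torsion. Hence $P$ is torsion. ∎

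## 7. Proofs of the main results

### Proof of Theorem A

We use induction on $\dim A$, over all infinite finitely generated fields. If $L$ is big, which includes the case $A=0$, there is nothing to prove. Otherwise $\alpha$ is defined.

**The degenerate case.** After a finite separable extension, there are a nonzero quotient $A'=A/K$ and an ample $H'$ on $A'$ with $H'\cdot\alpha=0$. Lemma 2.1, with $P=L+\Theta$, gives $\nu(D+H')=\nu(D)$.

Choose $A\to K$ so that $A\to A'\times K$ is an isogeny. Let $\zeta$ be the generic point of the image of $X$ in $A'$. The morphism $X_\zeta\to K_{k(\zeta)}$ has the same generic fibre $X_\eta$. By induction, $D|_{X_\zeta}$ is abundant.

By Lemma 2.2, $D$ is birationally the pullback of a nef divisor $L_T$ on a variety $T$ over $A'$, with $L_T+H'$ big. Then
$$\dim T=\nu(D+H')=\nu(D)=\nu(L_T).$$
So $L_T$ is big and $D$ is abundant. The generic Iitaka fibres of $D$ and $D|_{X_\zeta}$ coincide, so the last assertion also follows by induction.

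**The nondegenerate case.** By Proposition 5.1(2), $\mathcal V\subset f_*\mathcal O(N)$, where $N-K_Z-mL$ is supported on null divisors. Take $n_0$ as in Proposition 6.1. Let $Z_1\to Z$ be the normalisation of a reduced component of $Z\times_{A,[n_0]}A$.

A basis of $H^0([n_0]^*\mathcal V)$ gives sections of $N$ on $Z_1$ whose span contains the pullback of $V_\eta$. Since $N\cdot\alpha=0$, the divisors of the nonzero ones lie over null divisors. This has two consequences.

First, pushing forward shows that $K_Z+mL$ is $\mathbb Q$-linearly equivalent to a divisor with null support. The same holds for $m+1$. Hence
$$L\sim_{\mathbb Q}\Gamma,\qquad \Gamma\text{ supported on null divisors.}$$

Second, the minimal polynomials over $k(Z)$ of ratios of these sections have null functions as coefficients. By Lemma 4.1(1), there are therefore $\rho$ algebraically independent null functions.

Replace $Z$ by the normalised graph of the resulting map to $(\mathbb P^1)^\rho$. The new exceptional divisors are null by the projection formula. Let $Z\to T$ be the Stein factorisation, with generic fibre $G$. Let $H_T$ be the pullback of $\mathcal O(1,\dots,1)$.

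We have $H_T\cdot\alpha=0$. By Lemmas 2.1 and 5.2, $\nu(L+H_T)=\rho=\dim T$. Hence $L|_G\equiv0$. Since $L+\Theta$ is big and $\dim G=g$, the map $G\to A_{k(T)}$ is generically finite and surjective.

We claim that every null prime divisor $Q$ meeting $G$ is exceptional for this map. Let $Z'$ be the intersection of $g-1$ generic members of $|\Theta|$. It has relative dimension one over $T$. If $Q$ were not exceptional, then $Q\cap Z'$ would dominate $T$. So $Q+bH_T$ would be big on $Z'$ for $b\gg0$. As $\alpha=L^\rho\Theta^{g-1}$, this would give $(Q+bH_T)\cdot\alpha>0$, a contradiction.

Thus $\Gamma|_G$ is exceptional and numerically trivial, so it vanishes by the negativity lemma. Hence $L|_G\sim_{\mathbb Q}0$. By Lemma 2.2, $L$ is birationally the pullback of a nef divisor on a model of $T$. That divisor is big, because $\nu=\dim T$. So $D$ is abundant, and its generic Iitaka fibre maps onto $A$. ∎

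### Proof of Theorem B

We first show that **if $(X,\Delta)$ is strongly $F$-regular and $K_X+\Delta$ is $f$-nef, then $K_X+\Delta$ is nef.**

Put $M=K_X+\Delta+\epsilon H$ with $H$ ample, and let $\tau=\inf\{t\ge0:M+t\Theta\text{ is nef}\}$. For $j$ large and divisible, put
$$N=jM+(\lfloor(j-1)\tau\rfloor+1)\Theta.$$
Then $M'=N-K_X-\Delta$ is ample. For $e\gg0$, the sheaf $\mathcal G=F^e_*\mathcal O(K_X+\lceil qM'\rceil)$ surjects onto $\mathcal O(N)$.

By Serre vanishing and relative regularity, $\mathcal G$ is $f$-globally generated, and $(f_*\mathcal G)(g\Theta)$ is $0$-regular. So $N+g\Theta$ is globally generated. Hence $j\tau\le(j-1)\tau+g+1$, that is, $\tau\le g+1$.

Apply this to the étale covers induced by $[l]$. It shows that $K_X+\Delta+(g+1)\Theta/l^2$ is nef for every $l$, which proves the assertion.

In particular $D$ is nef, and Theorem A applies. There are a birational model $\tilde X$ and a fibration $\tilde X\to T$ with $D\sim_{\mathbb Q}L_T$, where $L_T$ is nef and big. The geometric generic fibre maps onto a translate of an abelian subvariety $K$, which is defined over a finite separable extension of $k$.

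After blowing up, $T$ maps to $A'=A/K$, and $\tilde X\to T\times_{A'}A$ is surjective with normal target. Relative semiampleness descends along such a morphism, by Stein factorisation and norms. So $L_T$ is semiample on $T\times_{A'}A$ over $A$. By faithfully flat descent, $L_T$ is semiample over $A'$. It is therefore the pullback of a divisor $\bar L$ on a variety $\bar T$, with $\bar L$ ample over $A'$.

Let $H'$ be ample on $A'$. Since $L_T$ is big, $D\sim_{\mathbb Q}\epsilon H'+E'$ on $X$, with $\epsilon>0$ and $E'\ge0$. For small $\delta>0$ the pair $(X,B+\delta E')$ is strongly $F$-regular. Its log canonical divisor
$$D+\delta E'\sim_{\mathbb Q}(1+\delta)D-\delta\epsilon H'$$
is $f$-nef, hence nef.

So $\bar L-\epsilon'H'$ is nef for some $\epsilon'>0$, while $\bar L+bH'$ is ample for $b\gg0$. Therefore $\bar L$ is ample and $D$ is semiample. ∎

### Proof of Corollary C

The generic fibre of the Albanese map is a klt pair of dimension at most two. Its nef log canonical divisor is semiample. For surfaces this is Tanaka's abundance theorem over arbitrary fields [Ta].

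The generic fibre also has a crepant terminal model. This model is regular, and its boundary is effective with multiplicity less than one at every point. Such a pair is strongly $F$-regular, because an element of order less than $q$ in a regular local ring does not lie in $\mathfrak m^{[q]}$. Theorem A now gives $\kappa(D)=\nu(D)$.

By Lemma 2.2, $D$ is birationally the pullback of a nef and big divisor on a variety of dimension $\nu(D)$. That divisor is semiample if $\nu(D)\le1$. It is also semiample if $\nu(D)=2$ and $k=\overline{\mathbb F}_p$ [Keel].

For klt threefold pairs, a nef $D$ is semiample if it is big and $k=\overline{\mathbb F}_p$ [MNW], or if $\kappa(D)\ge1$ and $p>3$ [Xu]. This covers the remaining cases. ∎

**Remark.** Hypothesis (1) of Theorem A cannot be dropped. Let $X=\mathbb P(\mathcal O\oplus P)$ over an elliptic curve, with $P$ non-torsion of degree zero. Let $C_0,C_\infty$ be the two natural sections, and take $B=2C_0$. Then $D\sim C_0-C_\infty$ is trivial on the generic fibre and numerically trivial, but it is not torsion.
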